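\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\Pf}{{\rm Pf}}

\title{On the genus and volume of the fibers of rational maps from hyper-K\"{a}hler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound from below the geometric genus and the canonical volume of the general fiber of a rational fibration of a projective hyper-K\"{a}hler manifold of dimension $2n$. The bounds hold for fibers of every dimension $k<n$, with no assumption on the Hodge structure. When $k/n$ stays away from $0$ and $1$, the genus is at least exponential in $n$, and examples show that this is the right type of growth. This extends and strengthens a theorem of Voisin on fibrations into curves.
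\end{abstract}

\section{Introduction}

Among the birational invariants inspired by the measures of irrationality of \cite{bdelu} is the fibering genus ${\rm fibgen}(X)$, defined by Voisin \cite{voisin} as the least genus of the general fiber of a rational fibration of $X$ into curves. We study here the same problem for fibers of arbitrary dimension.

All varieties are complex, and hyper-K\"{a}hler manifolds are assumed projective and irreducible. A fibration is a dominant rational map $X\dashrightarrow B$ with connected general fiber and $0<\dim B<\dim X$. Its general fiber $F$ is taken on a resolution of the map, so that $F$ is smooth and projective. If $\dim F=k$, we write $p_g(F)=h^0(F,K_F)$ and ${\rm vol}(F)=\limsup_l k!\,h^0(F,lK_F)/l^k$. For a curve of genus $g\geq1$, these numbers are $g$ and $2g-2$.

\begin{Defi}
We denote by ${\rm fibgen}_k(X)$, resp. ${\rm fibvol}_k(X)$, the infimum of $p_g(F)$, resp. ${\rm vol}(F)$, over all fibrations of $X$ whose general fiber $F$ has dimension $k$.
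\end{Defi}

Thus ${\rm fibgen}_1={\rm fibgen}$. At the other extreme, the geometric genus of the members of a pencil is studied by Ein and Lazarsfeld in \cite{einlaz}.

Let $X$ be a hyper-K\"{a}hler manifold of dimension $2n$. Voisin proves in \cite[Theorem 1.5]{voisin} that
\begin{equation}\label{eqvoisin}
{\rm fibgen}(X)\geq \min\big(n+2,\ 2^{\lfloor (b_{2,{\rm tr}}-3)/2\rfloor}\big),
\end{equation}
provided that $n\geq3$, $b_{2,{\rm tr}}\geq5$ and the Mumford-Tate group of $H^2(X,\mathbb{Q})_{\rm tr}$ is maximal. She suggests that $n+2$ should be replaced by $2n-1$. Under the same Hodge-theoretic assumptions, Bai \cite[Theorem 1.3]{bai} replaces it by $n+\lceil(-1+\sqrt{8n-7})/2\rceil$.

For fibers of higher dimension, it follows from the work of Amerik and Campana \cite[Proposition 3.4]{amca} that $F$ is of general type when $k<n$. This range cannot be enlarged: composing a Lagrangian fibration with a fibration of its base, one gets fibers of volume $0$ in every dimension $k\geq n$. Our main result gives numerical bounds in the whole range $k<n$.

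\begin{theo}\label{theomain}
Let $X$ be a hyper-K\"{a}hler manifold of dimension $2n$, and let $F$ be the general fiber of a fibration of $X$. Assume that $k:=\dim F<n$.

(i) The canonical map of $F$ is generically finite onto its image, and
$${\rm vol}(F)\geq\prod_{c=0}^{k-1}\max(1,\,n-k-c).$$

(ii) For every integer $c$ with $0\leq c\leq\min(k-1,n-k)$, one has
$$\binom{p_g(F)+1}{2}\geq\binom{2(n-k-c)}{c}.$$
In particular, $p_g(F)\geq 2^{\min(k-1,\,\lfloor (n-k)/3\rfloor)}$.

(iii) One has $p_g(F)\geq n+1$. If $k=1$, one has $p_g(F)\geq 2n-1$.
\end{theo}

For curves, this is the bound suggested by Voisin, without the assumptions and without the second term of (\ref{eqvoisin}). The main point of the theorem is however its behavior when $k$ grows, which should be compared with the following examples.

\begin{theo}\label{theoex}
There is a $K3$ surface $S$ such that, for all $1\leq k<n$,
$${\rm fibgen}_k(S^{[n]})<4^n,\qquad {\rm fibvol}_k(S^{[n]})\leq 2^n(3n/2)^k,\qquad {\rm fibgen}_{n-1}(S^{[n]})=n+1.$$
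\end{theo}

The bound $n+1$ is thus attained for every $n\geq2$. For $n=2$ we get a fourfold of fibering genus $3$, whose existence is asked about in \cite[Question 1.6]{voisin}. The two theorems together give the following.

\begin{coro}\label{corogrowth}
Let $g(n,k)$ and $v(n,k)$ be the infima of ${\rm fibgen}_k(X)$ and ${\rm fibvol}_k(X)$ over all hyper-K\"{a}hler manifolds $X$ of dimension $2n$. Let $\epsilon>0$. Then
$$2^{\epsilon n/3-1}\leq g(n,k)<4^n\quad\mbox{if }\ \epsilon n\leq k\leq(1-\epsilon)n,$$
$$(n/6)^k\leq v(n,k)\leq 2^n(3n/2)^k\quad\mbox{if }\ 1\leq k\leq n/2.$$
In particular, $\log v(n,k)=k\log n+O(n)$ for $k\leq n/2$.
\end{coro}

The exponential bound persists for $k\geq n$ if the fibers are far from being coisotropic. Let $\sigma$ be the symplectic form, and let $2\nu$ be the rank of $\sigma$ on $T_{F,x}^{\perp}\subset T_{X,x}$, for a general point $x$. One has $\nu\geq n-k$, and $\nu=0$ exactly when the fibers are coisotropic.

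\begin{theo}\label{theonu}
The general fiber $F$ of any fibration of a hyper-K\"{a}hler manifold satisfies $p_g(F)\geq2^{\min(k-1,\,\lfloor\nu/4\rfloor)}$, where $k=\dim F$.
\end{theo}

We finally consider the degree of irrationality ${\rm irr}(W)$ of a variety $W$, that is, the least degree of a dominant rational map $W\dashrightarrow\mathbb{P}^{\dim W}$. The results of Alzati and Pirola \cite{alpi} give ${\rm irr}(X)\geq n+1$. The same bound holds for the fibers of any fibration, and it drops by at most $c$ in codimension $c$.

\begin{theo}\label{theoirr}
Let $X$ be a hyper-K\"{a}hler manifold of dimension $2n$ with a fibration of relative dimension $k$, and let $F$ be the fiber through a very general point $x$. Then every irreducible subvariety $W\subset F$ of codimension $c<k$ containing $x$ satisfies ${\rm irr}(W)\geq n+1-c$.
\end{theo}

The arguments of \cite{voisin} and \cite{bai} rest on the variation of Hodge structure of the fibers and on the Kuga-Satake construction. We use instead the matrix $\pi$ of Poisson brackets of local coordinates on $B$, viewed as a function on $F$. Its Pfaffians give canonical forms on $F$. The key step (Corollary \ref{coroballs}) shows that $\pi(y)-\pi(x)$ has small rank only in large codimension. It is proved by letting correspondences act on the powers of $\sigma$, a method that goes back to Mumford \cite{mumford} and to \cite{alpi}. The Eagon-Northcott complex then produces many independent forms.

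Our results do not determine the growth when $k=o(n)$. In that range the lower bounds are subexponential, while our upper bounds remain exponential. In particular we do not answer the following.

\begin{question}
For fixed $k$, for instance $k=1$, does $g(n,k)$ grow exponentially with $n$?
\end{question}

\section{Correspondences over the base of a fibration}

\subsection{A vanishing lemma}

In this section and the next one, $X$ is a hyper-K\"{a}hler manifold of dimension $2n$, and $f:\tX\rightarrow B$ is a resolution of a fibration of $X$, with $\tX$ and $B$ smooth and projective. The general fiber has dimension $k$, and $m:=\dim B=2n-k$. We do not assume $k<n$ unless this is stated. We still write $\sigma$ for the pull-back of the symplectic form to $\tX$. By \cite{beauville}, the algebra of holomorphic forms on $\tX$ is
\begin{equation}\label{eqforms}
\bigoplus_i H^0(\tX,\Omega^i_{\tX})=\mathbb{C}[\sigma]/(\sigma^{n+1}).
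\end{equation}
This is the only property of $X$ that we use. It implies that $B$ has no nonzero holomorphic form of positive degree, because the contraction of $\sigma^j$, $1\leq j\leq n$, with a nonzero vector at a general point is nonzero.

Let $2s$ be the generic rank of $\sigma$ on the fibers of $f$. We denote by $U\subset\tX$ the dense open set where $\sigma$ is nondegenerate, $f$ is smooth, and $\sigma$ has rank $2s$ on ${\rm Ker}\,df$. The restrictions of $\sigma$ to a subspace and to its orthogonal have the same kernel, so that $k-2s=m-2\nu$, that is,
$$\nu=n-k+s.$$

Let $Z$ be a smooth projective variety of dimension $2n+e$, and let $p:Z\rightarrow\tX$ be surjective. If $\theta$ is a closed form of type $(i,e)$ on $Z$, the current $p_*\theta$ is closed of type $(i-e,0)$. It is thus a holomorphic form, which vanishes if $i<e$. Over the regular values of $p$, it is obtained by integrating along the fibers. For $e=0$, it is the usual trace.

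\begin{lemm}\label{levanish}
With $p:Z\rightarrow\tX$ as above, assume that $f\circ p=h\circ q$ for morphisms $q:Z\rightarrow Y$ and $h:Y\rightarrow B$, where $Y$ is smooth projective of dimension $m+c+e$ and $0\leq c<k$. Then
$$p_*(q^*\alpha\wedge\overline{\beta})=0$$
for all $j>c$, $\alpha\in H^0(Y,\Omega_Y^{2j+e})$ and $\beta\in H^0(Z,\Omega_Z^e)$.
\end{lemm}

\begin{proof}
We may assume $j\leq n$. By (\ref{eqforms}), we have $p_*(q^*\alpha\wedge\overline{\beta})=\lambda\sigma^j$ for some $\lambda\in\mathbb{C}$. Let $a=\max(0,m+c+1-2j)$ and $x\in U$. We claim that there is a holomorphic $a$-form $\gamma$, defined near $f(x)$, such that $\sigma^j\wedge f^*\gamma$ is nonzero at $x$.

This is clear if $a=0$. Otherwise, let $i=m-a=2j-c-1$, so that $j\leq i<m$. Starting from $T_0={\rm Ker}\,df_x$, we construct subspaces $T_0\subset T_1\subset\dots\subset T_i\subset T_{\tX,x}$ with $\dim T_l=k+l$. If $\sigma_{|T_l}$ has a nonzero vector $v$ in its kernel, we add to $T_l$ a vector $w$ with $\sigma(v,w)\neq0$, and the rank increases by $2$. If $\sigma_{|T_l}$ is nondegenerate, we add any vector not in $T_l$. By induction, the rank of $\sigma_{|T_l}$ is at least $\min(2l,k+l-1)$. As $i\geq j$ and $k\geq c+1$, the rank of $\sigma_{|T_i}$ is at least $2j-1$, hence at least $2j$. The claim follows by taking for $\gamma$ a product of $a$ one-forms cutting out $df_x(T_i)$ in $T_{B,f(x)}$.

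On the other hand, the holomorphic form $\alpha\wedge h^*\gamma$ has degree $2j+e+a>\dim Y$, so it is zero. The projection formula, over the open set where $\gamma$ is defined, gives $\lambda\sigma^j\wedge f^*\gamma=0$. Hence $\lambda=0$.
\end{proof}

\subsection{Proof of Theorem \ref{theoirr}}

Fix integers $c<k$ and $d$. Suppose that the subvarieties of dimension $k-c$ of the fibers of $f$ with degree of irrationality $d$ are not contained in a countable union of proper closed subsets of $\tX$. We have to show that $d\geq n+1-c$.

As Hilbert schemes have countably many components, such subvarieties, with their maps to $\mathbb{P}^{k-c}$, fit in a dominating family. After resolving, we get smooth projective varieties $Z$, $Y$ and morphisms
$$p:Z\rightarrow\tX,\qquad \psi:Z\rightarrow Y\times\mathbb{P}^{k-c},\qquad h:Y\rightarrow B$$
with the following properties. The map $p$ is surjective, and $\psi$ is generically finite of degree $d$. If $q={\rm pr}_1\circ\psi$, then $f\circ p=h\circ q$, and $p$ maps the general fiber of $q$ birationally onto its image. If $\dim Z>2n$, the general fiber of $p$ is not contracted by $q$, and we can replace $Y$ by a general hyperplane section. We may thus assume that $\dim Z=2n$ and $\dim Y=m+c$.

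The traces $\psi_*p^*\sigma^j$ are holomorphic forms on $Y\times\mathbb{P}^{k-c}$, hence they come from $Y$. Near a general point, they are the power sums of the $d$ local branches of $p^*\sigma$. Forms of even degree commute, so by Newton's identities the elementary symmetric functions of these branches also come from holomorphic forms on $Y$. We thus have on $Z$ a relation
\begin{equation}\label{eqmonic}
p^*\sigma^d+\sum_{i=1}^d q^*\eta_i\wedge p^*\sigma^{d-i}=0,\qquad \eta_i\in H^0(Y,\Omega_Y^{2i}).
\end{equation}

Let $j$ be the largest integer for which some $\alpha\in H^0(Y,\Omega_Y^{2j})$ satisfies $p_*q^*\alpha\neq0$. It exists since $p_*1\neq0$, and $j\leq c$ by Lemma \ref{levanish}. We multiply (\ref{eqmonic}) by $q^*\alpha$ and apply $p_*$. By maximality of $j$, the terms involving the $\eta_i$ disappear, and we get $(p_*q^*\alpha)\wedge\sigma^d=0$. By (\ref{eqforms}), $p_*q^*\alpha$ is a nonzero multiple of $\sigma^j$. Hence $j+d\geq n+1$, and $d\geq n+1-c$. \qed

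\subsection{The rank of the difference of the two symplectic forms}

Let $R=U\times_BU$. This is a smooth variety of dimension $2n+k$, which carries the $2$-form
$$\tau={\rm pr}_2^*\sigma-{\rm pr}_1^*\sigma.$$

\begin{prop}\label{proprank}
Let $\Gamma\subset R$ be an irreducible closed subvariety of codimension $c<k$ containing the diagonal, and let $2r$ be the generic rank of $\tau_{|\Gamma}$. Then
$$r\geq n-c+\max(0,s-c).$$
\end{prop}

\begin{proof}
Let $t=\max(0,s-c)$, and let $(x,y)$ be a general point of $\Gamma$. The projection ${\rm pr}_1:\Gamma\rightarrow U$ is dominant, hence smooth at $(x,y)$. Its fiber $\Gamma_x$ has codimension $c$ in the fiber of $f$ through $y$. The rank of $\sigma$ on $T_{\Gamma_x,y}$ is thus at least $2t$, and we can choose a subspace $E\subset T_{\Gamma_x,y}$ of dimension $2t$ on which $\sigma$ is nondegenerate.

Choose $k-c-2t$ hypersurfaces of $\tX$, smooth at $y$, whose tangent hyperplanes cut out $E$ in $T_{\Gamma_x,y}$. Let $Y_0$ be the component of their intersection through $y$, and let $Z_0$ be the component of $\Gamma\cap{\rm pr}_2^{-1}(Y_0)$ through $(x,y)$. Then
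$$\dim Y_0=m+c+2t,\qquad \dim Z_0=2n+2t,$$
and ${\rm pr}_1:Z_0\rightarrow U$ is smooth at $(x,y)$, with vertical tangent space $E$. Take smooth projective models $Y$ of $Y_0$ and $Z$ of $Z_0$ such that $Y$ maps to $\tX$ and the two projections induce morphisms $p:Z\rightarrow\tX$ and $q:Z\rightarrow Y$. Let $\sigma_1=p^*\sigma$, and let $\sigma_2$ be the pull-back of $\sigma$ to $Z$ through $Y$.

Using (\ref{eqforms}), we define numbers $\lambda_0,\dots,\lambda_{n+t}$ by
$$p_*(\sigma_2^j\wedge\overline{\sigma}_2^{\,t})=\lambda_j\,\sigma^{j-t}\quad\mbox{for }\ t\leq j\leq n+t.$$
For $j<t$, the left hand side vanishes and we put $\lambda_j=0$. The number $\lambda_t$ is the integral of $\sigma_2^t\wedge\overline{\sigma}_2^{\,t}$ on a general fiber of $p$, so it is nonzero by the choice of $E$. Lemma \ref{levanish}, with $e=2t$, gives $\lambda_j=0$ for $j>t+c$. Hence at least $t+n-c$ of the $\lambda_j$ are zero.

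Now $(\sigma_2-\sigma_1)^{r+1}=0$ on $Z$. Multiplying by $\sigma_2^a\wedge\overline{\sigma}_2^{\,t}$ and applying $p_*$, we find
$$\sum_{i=0}^{r+1}(-1)^i\binom{r+1}{i}\lambda_{a+i}=0\quad\mbox{whenever }\ a\geq0,\ \ a+r+1\leq n+t.$$
Indeed, all the terms are zero if $a+r+1<t$, and otherwise the sum is, up to sign, the coefficient of the nonzero form $\sigma^{a+r+1-t}$. These relations say that $j\mapsto\lambda_j$ agrees on $\{0,\dots,n+t\}$ with a polynomial of degree at most $r$. This polynomial is nonzero and has at least $t+n-c$ roots, so $r\geq t+n-c$.
\end{proof}

\section{Canonical forms on the fibers}

\subsection{The Poisson matrix}

For $x\in U$, let $\pi(x)\in\bigwedge^2T_{B,f(x)}$ be the image under $df$ of the bivector $\sigma_x^{-1}$. In local coordinates $z_1,\dots,z_m$ on $B$, this is the skew-symmetric matrix of the Poisson brackets $\{f^*z_i,f^*z_j\}(x)$. For $(x,y)\in R$, we put
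$$\delta(x,y)=\tfrac12\,{\rm rank}\,(\pi(y)-\pi(x)).$$

The form $\tau$ is the restriction to $R$ of a symplectic form on $U\times U$. The conormal space of $R$ at $(x,y)$ consists of the pairs $(-f^*\xi,f^*\xi)$ with $\xi\in\Omega_{B,f(x)}$, and the inverse symplectic form restricts on it to $\pi(y)-\pi(x)$. The kernel of this restriction is isomorphic to the kernel of $\tau$ on $T_{R,(x,y)}$, which therefore has dimension $m-2\delta(x,y)$. Hence
\begin{equation}\label{eqrank}
{\rm rank}\,\tau_{(x,y)}=2k+2\delta(x,y).
\end{equation}

For $0\leq c<k$, let $d_c=n-k-c+\max(0,s-c)$. This is a decreasing function of $c$, and
\begin{equation}\label{eqdc}
d_c\geq n-k-c,\qquad d_c\geq\nu-2c.
\end{equation}

\begin{coro}\label{coroballs}
Let $x\in U$ be general, and let $F$ be the fiber through $x$. For $0\leq c<k$, the set $\{y\in F\cap U:\ \delta(x,y)<d_c\}$ has codimension at least $c+1$ in $F$ near $x$.
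\end{coro}

\begin{proof}
Let $\Gamma$ be an irreducible component of the closed subset $\{\delta<d_c\}$ of $R$. If $\Gamma$ does not contain the diagonal, it does not contain $(x,x)$ for general $x$. Suppose that $\Gamma$ contains the diagonal and has codimension $c'\leq c$. By Proposition \ref{proprank} and (\ref{eqrank}), we get $\delta\geq d_{c'}\geq d_c$ at the general point of $\Gamma$, which is absurd. So $\Gamma$ has codimension at least $c+1$ in $R$, and the same holds for its fiber over a general point $x$.
\end{proof}

We can also regard $\pi$ as a morphism from $U$ to the total space of $\bigwedge^2T_B$.

\begin{lemm}\label{lefinite}
If $k<n$, the morphism $\pi$ is generically finite onto its image, and the image of a general fiber of $f$ is not a rational variety.
\end{lemm}

\begin{proof}
By (\ref{eqrank}) and the inequality $k<n$, we have
\begin{equation}\label{eqtaun}
\tau^n_{(x,y)}=0\quad\mbox{whenever }\ \pi(x)=\pi(y).
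\end{equation}
If the general fiber of $\pi$ has positive dimension, the Stein factorization of a resolution of $\pi$ is another fibration of $X$. Proposition \ref{proprank}, applied to this fibration with $c=0$, contradicts (\ref{eqtaun}). So $\pi$ is generically finite, say of degree $d$, onto its image.

Let $X'\rightarrow B$ be a smooth projective model of this image. If a general fiber of $X'\rightarrow B$ is rational, it has no holomorphic form of positive degree, and all holomorphic forms on $X'$ come from $B$. Hence they vanish in positive degree. The local branches $\sigma_1,\dots,\sigma_d$ of $\sigma$ near a general point of $X'$ then satisfy $\sum_i\sigma_i^j=0$ for all $j>0$. It follows that
$$\sum_{i=1}^d(\sigma_1-\sigma_i)^n=d\,\sigma_1^n\neq0.$$
This is a contradiction, since each term on the left vanishes by (\ref{eqtaun}).
\end{proof}

From now on we fix a general point $x\in U$, the fiber $F$ through $x$, and local coordinates $z_1,\dots,z_m$ at $f(x)$. For a subset $I\subset\{1,\dots,m\}$ of even cardinality, let $\Pf_I$ denote the corresponding principal Pfaffian, with $\Pf_\emptyset=1$. Let $P$ be the vector space of regular functions on $F\cap U$ spanned by the $\Pf_I(\pi)$.

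\begin{lemm}\label{lecanonical}
Multiplication by the section $\sigma^n$ of $K_{\tX|F}\cong K_F$ embeds $P$ in $H^0(F,K_F)$.
\end{lemm}

\begin{proof}
For $|I|=2i$, we have at the points of $U$ near $F$
$$\Pf_I(\pi)\,\frac{\sigma^n}{n!}=\pm f^*dz_I\wedge\frac{\sigma^{n-i}}{(n-i)!}.$$
Indeed, both sides are alternating and multilinear in the covectors $f^*dz_l$, $l\in I$, and the identity is immediate for covectors taken from a symplectic basis. The right hand side is a holomorphic section of $K_{\tX}$ in a neighborhood of the whole fiber $F$.
\end{proof}

Consider now the skew-symmetric matrix of functions on $F\cap U$
$$M(y)=\pi(y)-\pi(x),$$
and let $P_j$ be the span of its principal Pfaffians of size $2j$. The principal Pfaffians of a bivector are the coefficients of its exponential in the exterior algebra. As $\exp M=\exp(-\pi(x))\wedge\exp\pi$, where the first factor is constant and invertible, we have $P=\sum_jP_j$. The elements of $P_j$ vanish to order at least $j$ at $x$, and their common zero locus is $\{y:\ \delta(x,y)<j\}$.

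We will need the following classical fact.

\begin{lemm}\label{leminors}
Every minor of $M$ is a linear combination of products of two elements of $P$.
\end{lemm}

\begin{proof}
Up to sign, each minor of $M$ is a principal Pfaffian of the skew-symmetric matrix $\left(\begin{smallmatrix}0&M\\ M&0\end{smallmatrix}\right)$. The symmetric matrix $\left(\begin{smallmatrix}0&1\\ 1&0\end{smallmatrix}\right)$ is congruent to the identity over $\mathbb{C}$, so a constant change of basis transforms $\left(\begin{smallmatrix}0&M\\ M&0\end{smallmatrix}\right)$ into $\left(\begin{smallmatrix}M&0\\ 0&M\end{smallmatrix}\right)$. Such a change of basis preserves the span of the principal Pfaffians. The nonzero principal Pfaffians of the last matrix are products of two principal Pfaffians of $M$.
\end{proof}

\subsection{Proof of Theorem \ref{theonu}}

We use the theorem of Eagon and Northcott \cite{eano} in the following form. Let $\mathcal{O}$ be a regular local ring, and consider a matrix of size $(N-c)\times N$, with $N>c\geq0$, whose entries lie in the maximal ideal. If the ideal $J$ of its maximal minors has height at least $c+1$, then the Eagon-Northcott complex is a minimal free resolution of $\mathcal{O}/J$. In particular, the $\binom{N}{c}$ maximal minors form a minimal system of generators of $J$.

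\begin{prop}\label{propgenus}
If $0\leq c<k$ and $d_c\geq0$, then
$$\binom{p_g(F)+1}{2}\geq\binom{2d_c}{c}.$$
If moreover $d_c\geq2c$, then $p_g(F)\geq2^c$.
\end{prop}

\begin{proof}
Let $N=2d_c$. If $N\leq c$, the first inequality holds because $p_g(F)\geq1$. Assume $N>c$. For constant matrices $A$ and $A'$ of sizes $(N-c)\times m$ and $m\times N$, consider the $(N-c)\times N$ matrix $AMA'$.

Fix $y$ such that $M(y)$ has rank $\rho\geq N$. The matrices $A$ for which $AM(y)$ is not of rank $N-c$ form a subset of codimension $\rho-(N-c)+1\geq c+1$. For any other $A$, the linear map $A'\mapsto AM(y)A'$ is onto the space of $(N-c)\times N$ matrices, in which those of nonmaximal rank have codimension $c+1$. Thus the pairs $(A,A')$ such that $AM(y)A'$ has nonmaximal rank form a subset of codimension at least $c+1$.

Counting dimensions on the set of triples $(y,A,A')$, we conclude that for general $(A,A')$, the degeneracy locus of $AMA'$ has codimension at least $c+1$ in the open set $\{{\rm rank}\,M\geq N\}$ of $F\cap U$. The complement of this open set has codimension at least $c+1$ near $x$, by Corollary \ref{coroballs}. Hence the ideal of maximal minors of $AMA'$ has height at least $c+1$ in $\mathcal{O}_{F,x}$.

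Since $M(x)=0$, the theorem of Eagon and Northcott applies, and the $\binom{N}{c}$ maximal minors of $AMA'$ are linearly independent over $\mathbb{C}$. They are linear combinations of minors of $M$, so they lie in the image of ${\rm Sym}^2P$ by Lemma \ref{leminors}. As $\dim P\leq p_g(F)$ by Lemma \ref{lecanonical}, the first inequality follows. If $d_c\geq2c$, it gives $p_g(F)^2\geq\binom{4c}{c}\geq4^c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theonu}]
Let $c=\min(k-1,\lfloor\nu/4\rfloor)$. By (\ref{eqdc}), we have $d_c\geq\nu-2c\geq2c$, and Proposition \ref{propgenus} applies.
\end{proof}

\subsection{Proof of Theorem \ref{theomain}}

We now assume $k<n$. By Lemma \ref{lefinite}, the general point $x$ is then isolated in the common zero locus of $P_1$.

\begin{proof}[Proof of (i)]
The space $P$ contains $1$ and the entries of $\pi$. Lemmas \ref{lefinite} and \ref{lecanonical} thus show that the canonical map of $F$ is generically finite. The linear system defined by $P$ has no base point on $F\cap U$. After blowing up $F$ away from $F\cap U$, we may assume that its moving part is a base point free subsystem of $|L|$ for some line bundle $L$. As $L$ is nef and $K_F-L$ is effective, we have ${\rm vol}(F)\geq L^k$.

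Let $a_c=\max(1,n-k-c)$. We prove by descending induction on $c\leq k$ that every irreducible subvariety $W\subset F$ of codimension $c$ containing $x$ satisfies
\begin{equation}\label{eqmult}
L^{k-c}\cdot W\geq a_c\,a_{c+1}\cdots a_{k-1}\,{\rm mult}_xW.
\end{equation}
This is trivial for $c=k$. Let $c<k$. Some element of $P_{a_c}$ does not vanish identically on $W$. If $n-k-c\geq1$, this follows from Corollary \ref{coroballs} and (\ref{eqdc}). Otherwise $a_c=1$, and it follows from the fact that $x$ is an isolated zero of $P_1$. We thus get a divisor $D\in|L|$ which does not contain $W$ and has multiplicity at least $a_c$ at $x$.

Write $D\cdot W=\sum_in_iW_i$, with $n_i>0$ and $W_i$ irreducible of codimension $c+1$. By \cite[Section 12.4]{fulton}, we have
$$\sum_in_i\,{\rm mult}_xW_i\geq{\rm mult}_xD\cdot{\rm mult}_xW\geq a_c\,{\rm mult}_xW.$$
In the sum $L^{k-c}\cdot W=\sum_in_i\,L^{k-c-1}\cdot W_i$, all the terms are nonnegative since $L$ is nef. Applying the induction hypothesis to the $W_i$ containing $x$, we get (\ref{eqmult}). The case $W=F$ is the desired inequality.
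\end{proof}

\begin{proof}[Proof of (ii)]
The first inequality follows from Proposition \ref{propgenus} and (\ref{eqdc}). For the second one, we take $c=\min(k-1,\lfloor(n-k)/3\rfloor)$, so that $d_c\geq n-k-c\geq2c$.
\end{proof}

\begin{proof}[Proof of (iii)]
Assume first $k=1$. By Theorem \ref{theoirr}, a very general fiber has gonality at least $n+1$. By Brill-Noether theory, a curve of genus $g$ has gonality at most $(g+3)/2$. Hence $g\geq2n-1$, which is at least $n+1$ since $n\geq2$.

Assume now $k\geq2$. Let $\mathfrak{m}$ be the maximal ideal of $\mathcal{O}_{F,x}$, let $J_j$ be the ideal generated by $P_j$, and let $\mu_j=\dim J_j/\mathfrak{m}J_j$. Expanding a Pfaffian along a row shows that $J_{j+1}\subset\mathfrak{m}J_j$. The surjection $\sum_{i\geq j}P_i\rightarrow J_j/\mathfrak{m}J_j$ thus vanishes on $\sum_{i>j}P_i$, and
$$p_g(F)\geq\dim P\geq\sum_j\mu_j.$$
We have $\mu_0=1$, and for $j\geq1$ the number $\mu_j$ is at least the height of $J_j$, by Krull's theorem. Hence $\mu_1\geq k$. Corollary \ref{coroballs}, with $c=0$ and $c=1$, gives $\mu_j\geq1$ for $j\leq n-k$ and $\mu_j\geq2$ for $1\leq j\leq n-k-1$. It follows that $\dim P\geq n$, with strict inequality if $n-k\geq3$.

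It remains to exclude the case where $\dim P=n$ and $n-k\leq2$. Let $F'\subset\mathbb{P}^{n-1}$ be the image of $F$ under the map defined by $P$. It is birational to $\pi(F\cap U)$, so by Lemma \ref{lefinite} it has dimension $k$ and is not rational. If $n-k=1$, then $F'=\mathbb{P}^{n-1}$, a contradiction.

If $n-k=2$, then $F'$ is a hypersurface. Since $\mu_2\geq1$, some Pfaffian of size $4$ of $M$ is nonzero, say $\Pf_{1234}(M)$. The element
$$1\cdot\Pf_{1234}(M)-M_{12}\cdot M_{34}+M_{13}\cdot M_{24}-M_{14}\cdot M_{23}\in{\rm Sym}^2P$$
vanishes on $F'$. It is nonzero, because $P=\mathbb{C}\oplus(P\cap\mathfrak{m})$ and only its first term lies outside ${\rm Sym}^2(P\cap\mathfrak{m})$. So $F'$ is an irreducible quadric, hence is rational, which is again a contradiction.
\end{proof}

\section{Hilbert schemes of an elliptic $K3$ surface}

Let $S$ be the elliptic $K3$ surface with Weierstrass equation
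$$v^2=u\,(u^2+a_4(t)\,u+a_8(t)),$$
where $a_4$ and $a_8$ are general polynomials of degrees $4$ and $8$. A general point of $S^{[n]}$ is an unordered collection of $n$ points $(t_i,u_i,v_i)$. Once general values of the $t_i$ are fixed and ordered, the remaining coordinates are subject to the equations
\begin{equation}\label{eqcover}
v_i^2=g_i(u_i),\qquad i=1,\dots,n,
\end{equation}
where $g_i$ is a cubic polynomial with three distinct roots, one of which is $0$. For $I\subset\{1,\dots,n\}$, we write $u_I=\prod_{i\in I}u_i$ and $v_I=\prod_{i\in I}v_i$.

\begin{proof}[Proof of Theorem \ref{theoex}]
Consider the rational map
$$S^{[n]}\dashrightarrow{\rm Sym}^n\mathbb{A}^1\times\mathbb{A}^{n-k},\qquad \{(t_i,u_i,v_i)\}\mapsto\Big(\{t_i\},\ \big(\textstyle\sum_it_i^{\,l}u_i\big)_{0\leq l<n-k}\Big).$$
Any $n-k$ columns of the Vandermonde matrix $(t_i^{\,l})$ are independent. So the map is dominant, and its general fiber $F$ is birational to the cover (\ref{eqcover}) of an affine subspace $H\cong\mathbb{A}^k$ of $\mathbb{A}^n$ on which no $u_i$ is constant. As $H$ is general among its translates, the $3n$ hyperplanes of $H$ on which the $g_i(u_i)$ vanish are distinct. The cover is thus irreducible, with Galois group $(\mathbb{Z}/2\mathbb{Z})^n$, and we have a fibration.

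Let $\phi:\overline{F}\rightarrow\mathbb{P}^k$ be the normalization of $\mathbb{P}^k\supset H$ in the function field of $F$. It has ramification index $2$ over these $3n$ hyperplanes and over the hyperplane at infinity. Hence $2K_{\overline{F}}\sim\phi^*\mathcal{O}(3n-2k-1)$. Pluricanonical forms on $F$ are regular on the smooth locus of $\overline{F}$, so
$${\rm vol}(F)\leq2^n\Big(\frac{3n-2k-1}{2}\Big)^k\leq2^n(3n/2)^k.$$

Next we decompose $H^0(F,K_F)$ under the Galois group. Let $\omega$ be a constant volume form on $H$. By regularity over $H$, an eigenvector is of the form $G\,\omega/v_I$, where $G$ is a polynomial. Regularity over the hyperplane at infinity requires $\deg G+k<3|I|/2$. The polynomials of degree at most $D$ form a space of dimension $\binom{D+k}{k}\leq2^{D+k}$. Therefore
$$p_g(F)\leq\sum_I2^{3|I|/2}=(1+2\sqrt2)^n<4^n.$$

For $k=n-1$, we use instead the map
$$S^{[n]}\dashrightarrow{\rm Sym}^n\mathbb{A}^1\times\mathbb{A}^1,\qquad \{(t_i,u_i,v_i)\}\mapsto\big(\{t_i\},\ u_1\cdots u_n\big).$$
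Its general fiber $F$ is birational to the cover (\ref{eqcover}) of the torus $\mathbb{T}=\{u_1\cdots u_n=\kappa\}$, with $\kappa$ general. The nonzero roots of the $g_i$ define $2n$ distinct reduced branch divisors in $\mathbb{T}$, so the cover is again irreducible with group $(\mathbb{Z}/2\mathbb{Z})^n$. Let $\omega$ now be an invariant volume form on $\mathbb{T}$. An eigenvector in $H^0(F,K_F)$ can be written
$$G\,\frac{u_I}{v_I}\,\omega,$$
where $G$ is a Laurent polynomial on $\mathbb{T}$.

For $i\neq j$, consider the toric divisor along which $u_i$ has order $1$, $u_j$ has order $-1$, and the other $u_l$ have order $0$. Along this divisor, $u_l^2/g_l(u_l)$ has order $1$ if $l\in\{i,j\}$ and order $0$ otherwise. The form $\omega$ has a logarithmic pole there, and so does its pull-back along any divisor lying over it. The function $Gu_I/v_I$ must therefore have positive order. This means that each monomial $u_1^{w_1}\cdots u_n^{w_n}$ of $G$ satisfies
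$$w_i-w_j+\tfrac12\,|I\cap\{i,j\}|>0\quad\mbox{for all }\ i\neq j.$$
Exchanging $i$ and $j$, we get $|w_i-w_j|<\frac12|I\cap\{i,j\}|\leq1$. Thus the $w_i$ are all equal, so that $G$ is constant on $\mathbb{T}$, and $I$ meets every pair $\{i,j\}$, so that $|I|\geq n-1$. Hence $p_g(F)\leq n+1$. Together with Theorem \ref{theomain}(iii), this gives ${\rm fibgen}_{n-1}(S^{[n]})=n+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corogrowth}]
The upper bounds are given by Theorem \ref{theoex}. If $\epsilon n\leq k\leq(1-\epsilon)n$, then $\min(k-1,\lfloor(n-k)/3\rfloor)\geq\epsilon n/3-1$, and we apply Theorem \ref{theomain}(ii). If $k\leq n/2$, Theorem \ref{theomain}(i) gives
\[
v(n,k)\geq k!\binom{n-k}{k}\geq\Big(\frac k3\Big)^k\Big(\frac{n-k}{k}\Big)^k\geq\Big(\frac n6\Big)^k.\qedhere
\]
\end{proof}

\end{document}
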